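\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\OB}{\mO\mathbb{B}^+}
\newcommand{\OA}{\mO\mathbb{A}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\ket}{\textup{k\'et}}
\newcommand{\proket}{\textup{prok\'et}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\Fil}{\mathrm{Fil}}
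\newcommand{\gr}{\mathrm{gr}}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The semistable comparison theorem for wildly ramified coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the semistable comparison theorem from semistable local systems to all de Rham local systems. The ring $B_{\st}$ is replaced by a ring $B_r$ of periods converging on a disc, whose radius is read off from the stalks. It follows that an upper ramification group $G_K^{r+}$ which acts trivially on $D_{\pst}$ of the stalks at tame points also acts trivially on $D_{\pst}$ of the cohomology. This bound is optimal. We also treat log smooth models with horizontal boundary, and show that for good reduction only unramified points need to be tested.
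\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent This article starts from the semistable comparison theorem of Diao--Duan--Yao \cite[Theorem 1.1]{DDY}. It has two aims.
\begin{enumerate}
\item[(a)] We remove the hypothesis that the coefficients are semistable, and prove a comparison theorem for every de Rham local system over a period ring between $B_{\st}$ and $B_{\dR}$.
\item[(b)] We deduce an optimal bound for the ramification of the extension over which the cohomology becomes semistable.
\end{enumerate}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$. Let $\pi$ be a uniformizer and let $C$ be the completion of $\overline K$. For real $r\ge0$, let $G_K^{r+}$ be the closure of the union of the upper ramification groups $G_K^u$ with $u>r$. Thus $G_K^{0+}$ is the wild inertia group. We use $G_K$-stable rings
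\[
B_{\st}\subset B_0\subset B_r\subset B_{\dR},
\]
which go back to Colmez \cite{Co}. Informally, $B_r$ consists of the periods which, up to a power of $t$, converge on the disc $|\pi/[\pi^\flat]-1|<|\pi|^r$ (Definition~\ref{def:Br}).

\begin{theorem}\label{main}
Let $\fY$ be a proper semistable formal scheme over $\mO_K$ with generic fiber $Y$, and let $\LL$ be a de Rham $\Z_p$-local system on $Y$. Suppose that $G_K^{r+}$ acts trivially on $D_{\pst}(\LL_y)$ for every classical point $y$ with $K(y)/K$ tamely ramified. Then the following hold for all $i$.
\begin{enumerate}
\item The de Rham comparison isomorphism restricts to an isomorphism
\[
H^i_{\et}(Y_C,\LL)\otimes_{\Z_p}B_r\cong H^i_{\dR}(Y,D_{\dR}(\LL))\otimes_KB_r .
\]
\item The representation $H^i_{\et}(Y_C,\LL)[1/p]$ becomes semistable over a finite Galois extension $K'/K$ with $\Gal(K'/K)^{r+}=1$. Thus there is an isomorphism
\[
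H^i_{\et}(Y_C,\LL)\otimes_{\Z_p}B_{\st}\cong D^i\otimes_{K'_0}B_{\st}
\]
compatible with Galois actions, Frobenius, monodromy and filtrations, where $D^i$ is a filtered $(\varphi,N,\Gal(K'/K))$-module with $D^i\otimes_{K'_0}K'=H^i_{\dR}(Y,D_{\dR}(\LL))\otimes_KK'$.
\end{enumerate}
\end{theorem}

Every de Rham local system satisfies the hypothesis for some $r$ (Corollary~\ref{cor:rank}). Here is how the theorem relates to earlier work.
\begin{enumerate}
\item The $C_{\st}$ conjecture for constant coefficients was proved by Tsuji \cite{Ts}. Semistable coefficients were studied by Faltings \cite{Fa} and Andreatta--Iovita \cite{AI}. For proper semistable formal schemes the theorem is due to Du--Moon--Shimizu and to Diao--Duan--Yao, and Inoue--Koshikawa have announced a generalization; see \cite[\S1]{DDY}. These results assume that $\LL$ is semistable. In that case they give more than Theorem~\ref{main}: one can take $K'=K$, and $D^i$ is log crystalline cohomology. We do not reprove this. For other $\LL$ we do not construct $D^i$ from the special fiber.
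\item For de Rham $\LL$, the comparison over $B_{\dR}$ is due to Scholze \cite{Sc} and, with boundary, to Diao--Lan--Liu--Zhu \cite{DLLZ2}; see also \cite{Ha}. Berger's theorem \cite{Be} then provides some $K'$, but does not bound it in terms of $\LL$. The relative monodromy theorems of \cite{DMY,Du} make $\LL$ semistable on suitable covers. We do not use them.
\item Colmez \cite{Co} discovered that the ramification of $D_{\pst}(V)$ is measured by the convergence of the de Rham periods of $V$. This idea is the basis of our proof. Convergent de Rham periods are also studied in \cite{GW,Wi}.
\item Part (2) is a $p$-adic analogue of a conjecture of Leal \cite{Le} on $\ell$-adic sheaves with $\ell\ne p$. That conjecture was proved in a geometric equal characteristic setting by Hu--Teyssier \cite{HT} and Hu \cite{Hu}.
\item Semistability of a local system can be tested at the generic points of the special fiber \cite{DLMS} or at classical points \cite{GY}. We prove a counterpart of these criteria for wild ramification. The points that we use imitate Borger's generic residual perfection \cite{Bo}.
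\end{enumerate}

\subsection{Log smooth models}
Theorem~\ref{main} is a special case of a more general statement. Let $\fY$ be a proper fs log formal scheme, log smooth of relative dimension $d$ over $\mO_K$ with its standard log structure. Concretely, \'etale locally there is a strict \'etale map
\begin{equation}\label{eq:chart}
\Spf R\longrightarrow\Spf \mO_K\langle P\rangle/(\chi^{m_0}-\pi),
\end{equation}
where $P$ is an fs monoid with $P^{\gp}\cong\Z^{d+1}$, and $m_0\in P$ is not divisible by $p$ in $P^{\gp}$. We assume that the generic fiber $Y$ is smooth, with log structure given by a normal crossings divisor, and we let $U$ be the complement of this divisor. We say that $\fY$ has \emph{good reduction} if we can always take $P=\N m_0\oplus\N^a\oplus\Z^{d-a}$.

Let $F/K$ be finite and let $V$ be a de Rham representation of $G_F$. Its \emph{slope} is
\[
\slope(V)=e(F/K)^{-1}\min\{u\ge0 : G_F^{u+}\text{ acts trivially on }D_{\pst}(V)\}.
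\]
If $F/K$ is tame, then $\slope(V)\le r$ means that $G_K^{r+}$ acts trivially on $D_{\pst}(V)$.

\begin{theorem}\label{general}
Let $\fY$ be as above and let $\LL$ be a de Rham $\Z_p$-local system on $U$. Let $\Sigma$ be a Zariski dense set of closed points of the special fiber $\fY_k$. Assume one of the following.
\begin{enumerate}
\item[(I)] We have $\slope(\LL_y)\le r$ for all classical points $y\in U$ specializing into $\Sigma$.
\item[(II)] The components of $\fY_k$ have multiplicities prime to $p$, and $\slope(\LL_y)\le r$ for all such $y$ with $K(y)/K$ tame.
\item[(III)] $\fY$ has good reduction, and $\slope(\LL_y)\le r$ for all such $y$ with $K(y)/K$ unramified.
\end{enumerate}
Then both conclusions of Theorem~\ref{main} hold for $H^i_{\et}(U_C,\LL)$ and the log de Rham cohomology $H^i_{\dR}(Y,D_{\dR,\log}(\LL))$. In cases (I) and (II), moreover, $\slope(\LL_y)\le r$ for every classical point $y\in U$.
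\end{theorem}

This gives a bound that does not involve the dimension of $Y$ or of the cohomology. Put $M(n)=\sum_{j\ge0}\lfloor n/(p^j(p-1))\rfloor$, and let $e_K$ be the absolute ramification index of $K$.

\begin{corollary}\label{cor:rank}
Let $\fY$ be as above and let $\LL$ be any de Rham $\Z_p$-local system of rank $n$ on $U$. Then Theorem~\ref{general} applies with $r=e_K\big(M(n)+\frac1{p-1}\big)$. If $n<p-1$, it applies with $r=0$, so that the cohomology becomes semistable over a tame extension of $K$.
\end{corollary}

In \S\ref{ss:sharp} we show that the bound $r$ is attained, and that ``tame'' cannot be replaced by ``unramified'' in (II). We also show that the statement fails for closed normal subgroups of $G_K$ in general, in place of $G_K^{r+}$.

\subsection{Strategy of the proof}
By Colmez's criterion, we must show that the periods of de Rham cohomology classes lie in $B_r$. Locally on $Y$, the periods of $\LL$ are power series in $d+1$ variables. A classical point determines a line in the corresponding polydisc, and the hypothesis says that the series converge on many such lines. Breuil--Kisin modules provide a bound that is uniform in the line, and a density argument turns it into a bound on a polydisc. We then pass to cohomology modulo $\Fil^n$. The Poincar\'e lemma costs denominators of valuation $O(\log n)$, and the primitive comparison theorem costs a bounded denominator. Neither changes the radius of convergence.

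\subsection*{Outline of the article}
\begin{itemize}
\item In \S\ref{s:rings} we study the rings $B_r$ and prove the uniform bound for Galois representations.
\item In \S\ref{s:local} we bound the local periods of a de Rham local system.
\item In \S\ref{s:global} we prove the comparison theorem and discuss its optimality.
\end{itemize}

\subsection*{Notation and convention}
\begin{itemize}
\item The valuation $v$ on $C$ and on $C^\flat$ is always normalized by $v(\pi)=1$. The symbol $a^\flat$ denotes a compatible system of $p$-power roots of $a$.
\item We fix compatible rational powers of $\pi^\flat$, and write $\varpi^q$ for the Teichm\"uller lift of $(\pi^\flat)^q$.
\item $\breve K\subset C$ is the completed maximal unramified extension of $K$. Slopes over finite extensions of $\breve K$ are defined as above. Slopes are unchanged by Tate twists and unramified base change. They do not increase under finite base change, since the Herbrand function of an extension of ramification index $e$ satisfies $\psi(u)\le eu$.
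\end{itemize}

\section{Period rings with a radius of convergence}\label{s:rings}

\noindent In this section $F\subset C$ is a finite extension of $\breve K$ with uniformizer $\pi_F$, and $\nu=v(\pi_F)$.

\subsection{Lattices}
Let $(S,S^+)$ be a perfectoid Huber pair over $(C,\mO_C)$. Put
\[
\bA=\Ainf(S^+)\otimes_{W(\bar k)}\mO_F,\qquad \bB=\mathbb B^+_{\dR}(S)[[y_1,\dots,y_d]],
\]
and filter $\bB$ by the powers of the kernel of $\theta\colon\bB\to S$. The kernel of $\theta\colon\bA\to S^+$ is generated by $\pi_F-[\pi_F^\flat]$.

\begin{definition}
For generators $\xi=(\xi_0,\dots,\xi_d)$ of $\Fil^1\bB$, let $\Lambda(\xi)\subset \bB$ be the ring of all sums $\sum_Ja_J\xi^J$ with $a_J\in\bA$. We call it a \emph{lattice} if $\pi_F-[\pi_F^\flat]\in\sum_i\xi_i\Lambda(\xi)$.
\end{definition}

\begin{lemma}\label{lem:lattice}
Let $\Lambda=\Lambda(\xi)$ be a lattice, with the induced filtration.
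\begin{enumerate}
\item We have $\Fil^n\Lambda=(\xi)^n\Lambda$ and $\gr\,\Lambda=S^+[\xi]\subset S[\xi]=\gr\,\bB$. The ring $\Lambda$ is complete for its filtration, $\Lambda/\Fil^n$ is $p$-adically complete, and $(\Lambda/\Fil^n)[1/p]=\bB/\Fil^n$.
\item Let $\iota_\alpha\colon\bB\to\bB_\alpha$ be filtered homomorphisms to rings of the same kind, carrying $\Lambda$ into lattices $\Lambda_\alpha$. Suppose that an element of $\gr^j\bB$ lies in $\gr^j\Lambda$ whenever all its images lie in $\gr^j\Lambda_\alpha$. Let $n\le\infty$ and $a\in\bB$. If $\iota_\alpha(a)\in\Lambda_\alpha+\Fil^n$ for all $\alpha$, then $a\in\Lambda+\Fil^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\sum_{|J|\ge n}a_J\xi^J\in\Fil^{n+1}$, then $\theta(a_J)=0$ for $|J|=n$, so these $a_J$ lie in $(\xi)\Lambda$. Part (1) follows by induction. For (2), suppose that $a\in\Fil^j$ with $j<n$. The class of $a$ in $\gr^j\bB$ lies in $\gr^j\Lambda$ by hypothesis. Subtract a lift in $\Fil^j\Lambda$ and continue.
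\end{proof}

\subsection{The rings $B_r$}
Now take $S=C$ and $d=0$, and put $z_F=\pi_F/[\pi_F^\flat]-1$. For rational $s\ge0$ we have the lattice
\[
A_{F,s}=\Lambda(x)\subset B_{\dR}^+,\qquad x=z_F/\varpi^s.
\]
An element of $A_{F,s}$ is a unit if and only if its image in $\mO_C$ is a unit. For all $a\in F^\times$ and all choices of $a^\flat$,
\begin{equation}\label{eq:teich}
a/[a^\flat]\in1+z_FA_{F,0}.
\end{equation}
Indeed, this is clear for $\pi_F$, and for a unit $a$ it holds because $a-[a^\flat]\in\ker(\theta|_{\bA})$. So $A_{F,s}$ does not depend on choices and is $G_F$-stable. Moreover $\pi/\varpi$ is a unit in it.

Every $a\in B_{\dR}^+$ can be written, not uniquely, as $\sum_j[a_j]z_F^j$ with $a_j\in C^\flat$. For any such expansion, any $q\in\Q$ and any $n\le\infty$, Lemma~\ref{lem:lattice}(1) gives
\begin{equation}\label{eq:exp}
a\in\varpi^qA_{F,s}+\Fil^n\iff v(a_j)+js\ge q\ \text{ for all }j<n.
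\end{equation}

\begin{definition}\label{def:Br}
For real $r\ge0$, put
\[
B^+_{F,r}=\bigcap_{s>r}A_{F,s}[1/p]=\Big\{\sum_j[a_j]z_F^j:\liminf_j v(a_j)/j\ge-r\Big\},\qquad B_{F,r}=B_{F,r}^+[1/t].
\]
For $F=\breve K$ and $\pi_F=\pi$ we write $z$, $A_s$, $B_r^+$ and $B_r$.
\end{definition}

Let $E_F$ be the minimal polynomial of $\pi_F$ over $W(\bar k)$. The element $E_F([\pi_F^\flat])$ generates $\ker(\Ainf\to\mO_C)$ and lies in $pA_{F,0}$. Hence $A_{\crys}\subset A_{F,0}$, and in particular $t\in A_{F,0}$. We embed $B_{\st}$ in $B_{\dR}$ by $\log[\pi_F^\flat]\mapsto-\log(1+z_F)$, so that $B_{\st}\subset B_{F,0}$. We also have
\begin{equation}\label{eq:t}
v(\theta(t/z_F))=v(\zeta_p-1)+v(\pi_FE_F'(\pi_F)),
\end{equation}
which is bounded in terms of $K$ and $[F:\breve K]$.

The next two results are logarithmic versions of results of Colmez \cite{Co}. We give proofs because we need the integral statement. For a finite Galois extension $L/F$, let $b(L/F)$ be $\nu$ times its largest upper ramification break, with $b(F/F)=0$. Suppose that $L\ne F$. Let $H$ be the minimal polynomial of $\pi_L$ over $F$, and put $\fd=v(H'(\pi_L))$ and $\kappa=\max_{\sigma\ne1}v(\sigma\pi_L-\pi_L)$. By \cite[IV, \S3]{Se1},
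\begin{equation}\label{eq:break}
b(L/F)=\fd+\kappa-\nu.
\end{equation}

\begin{lemma}\label{lem:alg}
Let $L/F$ be finite Galois.
\begin{enumerate}
\item If $s\ge b(L/F)$, then $\mO_L\subset A_{F,s}$, and $A_{L,\epsilon}\subset A_{F,s+\epsilon}$ for all rational $\epsilon\ge0$.
\item If $L\subset B_{F,r}$, then $b(L/F)\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $L\ne F$. Put $\beta=[\pi_L^\flat]$. The element $H(\beta)$ lies in $\ker(\theta|_\bA)$. Applying the map $\bA\to\mO_F$ induced by $\mO_{C^\flat}\to\bar k$, and using that $H$ is Eisenstein, we see that it is a generator. So
\begin{equation}\label{eq:H}
H(\beta)\in\varpi^\nu z_F\bA^\times.
\end{equation}

(1) Write $H(\beta+X)=\sum_jh_jX^j$. For $j\ge1$ we have $v(\theta h_j)\ge\fd-(j-1)\kappa$, with equality for $j=1$. Also $\ker(\theta|_\bA)\subset\varpi^{\nu+s}xA_{F,s}$ and $\nu+s\ge\fd+\kappa>\fd$. Hence $h_j\in\varpi^{\fd-(j-1)\kappa}A_{F,s}$ and $h_1\in\varpi^{\fd}A_{F,s}^\times$. It follows that the polynomial
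\[
\varpi^{-\nu-s}H(\beta+\varpi^{\nu+s-\fd}X)
\]
has coefficients in $A_{F,s}$. Its constant term is divisible by $x$ and its linear coefficient is a unit. By Hensel's lemma it has a root in $xA_{F,s}$. The corresponding root of $H$ in $B_{\dR}^+$ is $\pi_L$, so
\[
\pi_L-\beta\in\varpi^{\nu+s-\fd}xA_{F,s}\subset\beta xA_{F,s}.
\]
Thus $\mO_L=\mO_F[\pi_L]\subset A_{F,s}$ and $z_L\in xA_{F,s}$, which gives both assertions.

(2) Fix rationals $s'>s>r$ and put $A=A_{F,s}$. There is a nonzero $c\in A$ with $c\,\mO_L\subset A$. We claim that any $a\in B_{\dR}^+$ with $ca^j\in A$ for all $j\ge0$ lies in $A$. After dividing $c$ by a power of $x$, we may assume $\theta(c)\ne0$. Then $\theta(a)\in\mO_C$, so $a=a_0+xa_1$ with $a_0\in A$. Now $c(xa_1)^j\in A\cap\Fil^j=x^jA$, so $a_1$ has the same property as $a$. Iterating proves the claim. Hence $\mO_L\subset A$.

For nonzero $a\in A[1/p]$, put $w(a)=\min_j(v(a_j)+js')$. The minimum exists because $s'>s$. By \eqref{eq:exp}, it is the largest $q$ with $a\in\varpi^qA_{F,s'}$. The kernel of the surjection $\bA[[X]]\to A_{F,s'}$, $X\mapsto z_F/\varpi^{s'}$, is generated by $\pi_F-[\pi_F^\flat]-[\pi_F^\flat]\varpi^{s'}X$. So reduction of coefficients defines a homomorphism $A_{F,s'}\to\bar k[[X]]$. An element with $w\ge0$ has nonzero image exactly when $w=0$. Therefore $w$ is a valuation. Since $w(a)\le v(\theta a)$ for all $a$, equality holds for units of $A[1/p]$.

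Write $\beta-\pi_L=z_Fa$ with $a\in A[1/p]$. By \eqref{eq:H},
\[
a\prod_{\sigma\ne1}(\beta-\sigma\pi_L)\in\varpi^\nu\bA^\times,
\]
so all the factors are units of $A[1/p]$. Hence $w(\beta-\pi_L)=s'+\nu-\fd$. On the other hand, for $\sigma\ne 1$, the element $\beta-\pi_L$ is the difference of the units $\beta-\sigma\pi_L$ and $\pi_L-\sigma\pi_L$, both of valuation $v(\pi_L-\sigma\pi_L)$. So $s'+\nu-\fd\ge\kappa$. Let $s'$ tend to $r$ and use \eqref{eq:break}.
\end{proof}

A de Rham representation $V$ of $G_F$ is potentially semistable \cite{Be}. Let $L_V/F$ be the finite Galois extension cut out by the linear action of $G_F$ on $D_{\pst}(V)$. Then $\slope(V)=b(L_V/F)$.

\begin{proposition}\label{prop:colmez}
We have $\slope(V)\le r$ if and only if $D_{\dR}(V)\subset V\otimes B_{F,r}$. In this case $D_{\dR}(V)\otimes_FB_{F,r}=V\otimes B_{F,r}$.
\end{proposition}

\begin{proof}
Put $D=D_{\pst}(V)$ and $L=L_V$. Since $B_{\st}\subset B_{F,r}$, we have $V\otimes B_{F,r}=D\otimes B_{F,r}$. Also $D_{\dR}(V)=(D\otimes L)^{\Gal(L/F)}$. The matrix expressing a basis of $D_{\dR}(V)$ in a basis of $D$ lies in $\mathrm{GL}_n(L)$. Its entries generate $L$ over $F$, because $\Gal(L/F)$ acts faithfully on $D$. Now apply Lemma~\ref{lem:alg}.
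\end{proof}

\subsection{Uniform bounds}

\begin{lemma}\label{lem:degree}
If $V$ is de Rham of dimension $n$, then $[L_V:F]$ is bounded in terms of $n$ and $p$, and $\slope(V)\le e_K(M(n)+\frac1{p-1})$. If $n<p-1$, then $\slope(V)=0$.
\end{lemma}

\begin{proof}
The group $\Gal(L_V/F)$ commutes with Frobenius on $D_{\pst}(V)$, so the characteristic polynomials of its elements have coefficients in $\Q_p$. Its exponent is therefore bounded, and so is its order by Burnside's theorem on linear groups. Elements of $p$-power order have traces in $\Q_p\cap\Q(\mu_{p^\infty})=\Q$. By Schur's bound \cite{Se2}, the wild inertia subgroup has order $p^a$ with $a\le M(n)$. If $n<p-1$, then $a=0$. In general, for $L=L_V\ne F$, we have $\fd\le\nu-v(\pi_L)+ae_K$ and $\kappa\le v(\pi_L)+e_K/(p-1)$ by \cite[III, \S6 and IV, \S2]{Se1}. We conclude by \eqref{eq:break}.
\end{proof}

The next result says that a period is controlled by its $h$-jet, uniformly in the field and in the representation.

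\begin{proposition}\label{prop:uniform}
Fix integers $n,h,e$, a real $r\ge0$ and a rational $s>r$. There is an integer $c$ with the following property. Suppose that $[F:\breve K]\le e$. Let $T$ be a $G_F$-stable lattice in an $n$-dimensional de Rham representation $V$ with $\slope(V)\le r$, such that the jumps of the filtration on $D_{\dR}(V)$ lie in $[0,h]$. If $f\in D_{\dR}(V)$ lies in $T\otimes(A_{F,s}+\Fil^{h+1})$, then $p^cf\in T\otimes A_{F,s}$.
\end{proposition}

\begin{proof}
Call a matrix \emph{bounded in} a ring if some multiple of it by $p^c$ has entries in that ring, where $c$ depends only on $K,n,h,e,r,s$. Put $L=L_V$. Its degree over $\breve K$ is bounded by Lemma~\ref{lem:degree}. Fix a rational $\epsilon$ with $0<\epsilon<s-r$. Then $A_{L,\epsilon}\subset A_{F,s}$ by Lemma~\ref{lem:alg}.

Embed $\fS=W(\bar k)[[u]]$ in $\Ainf$ by $u\mapsto[\pi_L^\flat]$. Let $\fS^{\mathrm{PD}}\subset A_{\crys}$ be the $p$-completed divided power envelope of $\fS$ along $E_L(u)$. Since $V$ is semistable over $L$, the following two facts are available.
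\begin{itemize}
\item There are a free Breuil--Kisin module $\fM$ over $\fS$ of rank $n$ and height at most $h$, and a $\varphi$-equivariant injection $\jmath\colon\Ainf\otimes_{\varphi,\fS}\fM\to\Ainf\otimes T$. Its cokernel is killed by $([\varepsilon]-1)^h$, where $\varepsilon$ generates $\Z_p(1)$. See \cite[\S2.1]{Ki} and \cite[Theorem 3.2.2]{Li1}.
\item The projection $\fS^{\mathrm{PD}}[1/p]\otimes_{\varphi,\fS}\fM\to(\varphi^*\fM/u)[1/p]$ has a unique $\varphi$-equivariant section. The map $\jmath$ identifies the image of this section with the image of $D_{\st}(V|_{G_L})$ under the map $B_{\crys}^+[\log[\pi_L^\flat]]\otimes V\to B_{\crys}^+\otimes V$ sending $\log[\pi_L^\flat]$ to $0$. See \cite[Proposition 2.6]{Li2}.
\end{itemize}

\emph{Step 1: the section.} Let $\Phi(u)$ be the matrix of Frobenius on $\varphi^*\fM$ and put $\Phi_0=\Phi(0)$. Then $\varphi(E_L)^h\Phi^{-1}$ has entries in $\fS$. The matrix of the section is the limit $X$ of
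\[
X_m=\Phi\,\varphi(\Phi)\cdots\varphi^{m-1}(\Phi)\cdot\big(\Phi_0\,\varphi(\Phi_0)\cdots\varphi^{m-1}(\Phi_0)\big)^{-1}.
\]
In $A_{L,0}$, the element $u$ is $\pi_L$ times a unit, and $\varphi^j(E_L)$ is $p$ times a unit for $j\ge1$. As $\varphi^m(\Phi)\equiv\varphi^m(\Phi_0)$ modulo $u^{p^m}$, both $X_{m+1}-X_m$ and $X_{m+1}^{-1}-X_m^{-1}$ have entries in $u^{p^m}p^{-h(m+1)}A_{L,0}$. So $X^{\pm1}$ are bounded in $A_{L,0}$. Let $Q$ be the product of the matrix of $\jmath$ with $X$. Since $[\varepsilon]-1$ divides $t$ in $A_{\crys}$, both $Q$ and $t^hQ^{-1}$ are bounded in $A_{L,0}$.

\emph{Step 2: the monodromy.} Put $\ell=-\log(1+z_L)$. By the second fact, $D_{\dR}(V|_{G_L})$ has a basis whose matrix in a basis of $T$ is $\Pi=Q\exp(\ell N)$, where $N$ is a nilpotent matrix over $W(\bar k)[1/p]$. Since $\pi_L$ is not a $p$-th power in $L$, there is $g\in G_L$ such that $g(\pi_L^\flat)/\pi_L^\flat$ generates $\Z_p(1)$. We normalize $t$ by $g(\ell)=\ell+t$. If $\rho(g)$ is the matrix of $g$ on $T$, then $\rho(g)g(\Pi)=\Pi$, that is,
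\[
\exp(-tN)=Q^{-1}\rho(g)g(Q).
\]
So $t^h\exp(-tN)$ is bounded in $A_{L,0}$. The logarithm of a unipotent $n\times n$ matrix is given by a fixed rational polynomial of degree less than $n$. Hence $t^{hn+1}N$ is bounded in $A_{L,0}$. Its image in $\gr^{hn+1}$ shows, by \eqref{eq:t}, that $N$ is bounded in $W(\bar k)$. As $\ell$ is bounded in $A_{L,\epsilon}$, we conclude that $\Pi$ and $t^h\Pi^{-1}$ are bounded in $A_{F,s}$.

\emph{Step 3: conclusion.} Write $f=\Pi\gamma$ with $\gamma\in L^n$. Then $t^h\gamma=(t^h\Pi^{-1})f$ is bounded in $A_{F,s}$ modulo $\Fil^{h+1}$. Its image in $\gr^h$ shows, by \eqref{eq:t}, that $\gamma$ is bounded in $\mO_L$. Since $\mO_L\subset A_{F,s}$, the vector $f$ is bounded in $A_{F,s}$.
\end{proof}

\section{Local periods of de Rham local systems}\label{s:local}

\noindent From now on we are in the situation of Theorem~\ref{general}. Put $\delta=0$ in cases (I) and (II), and $\delta=1$ in case (III). In case (III) we only use charts as in the definition of good reduction.

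\subsection{Recollections}\label{ss:recall}
Let $\mX$ be the localization of $Y_{\proket}$ at $Y_{\overline K}$. We use the following results of Diao--Lan--Liu--Zhu.
\begin{enumerate}
\item[(R1)] The local system $\LL$ extends uniquely to $Y_{\ket}$, and $H^i:=H^i_{\et}(U_C,\LL)$ equals $H^i(Y_{C,\ket},\LL)$. It is finitely generated over $\Z_p$. The cone of
\[
R\Gamma(Y_{C,\ket},\LL)\otimes^L_{\Z_p}\mO_C\to R\Gamma(\mX,\widehat\LL\otimes\widehat\mO^+)
\]
has cohomology killed by $\mathfrak m_C$. See \cite[Theorems 4.6.1, 6.2.1 and Corollary 6.3.4]{DLLZ1}; the last statement follows from its mod $p$ version by passing to the limit.
\item[(R2)] The sheaf $\OB=\mO\mathbb B^+_{\dR,\log}$ has a log connection, and its de Rham complex is a filtered resolution of $\mathbb B_{\dR}^+$. A section $m$ of the log structure, together with roots $m^\flat$, gives $z_m=m/[m^\flat]-1\in\Fil^1\OB$. The element $1+z_m$ is multiplicative in $(m,m^\flat)$, and $\nabla z_m=(1+z_m)\dlog m$. If the $\dlog m_i$ form a basis of the log differentials, then locally $\OB=\mathbb B_{\dR}^+[[z_{m_1},\dots,z_{m_d}]]$. See \cite[\S\S2.2--2.4]{DLLZ2}.
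\item[(R3)] The sheaf $\mE=D_{\dR,\log}(\LL)$ is a filtered vector bundle with log connection. The inclusion $\mE\to\widehat\LL\otimes\mO\mathbb B_{\dR,\log}$ and the Poincar\'e lemma induce the comparison isomorphism $H^i_{\dR}(Y,\mE)\otimes B_{\dR}\cong H^i\otimes B_{\dR}$; see \cite[\S3]{DLLZ2}. At a classical point $y\in U$, the fiber of $\mE$ is $D_{\dR}(\LL_y)$ with its filtration \cite[Theorem 3.9]{LZ}.
\end{enumerate}

A Tate twist changes neither the hypotheses nor the conclusions. So we assume that $\Fil^0\mE=\mE$ and $\Fil^{h+1}\mE=0$. Then
\begin{equation}\label{eq:plus}
\mE\subset\widehat\LL\otimes\OB.
\end{equation}
To see this, recall that locally $\OB=\mathbb B_{\dR}^+[[y_1,\dots,y_d]]$, where the $\partial/\partial y_i$ are the components of $\nabla$, and $\Fil^0\mO\mathbb B_{\dR,\log}$ is the $t$-adic completion of $\mathbb B_{\dR}^+[y_1/t,\dots,y_d/t]$. All derivatives of a section $f$ of $\mE$ are again sections of $\mE$, so their constant terms lie in $\widehat\LL\otimes\mathbb B^+_{\dR}$. These constant terms are the Taylor coefficients of $f$, up to factorials.

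\subsection{An integral period sheaf}
Let $\Spf R$ be a connected chart as in \eqref{eq:chart}. The ring $R$ is normal, by log regularity \cite[Theorem 4.1]{Ka} and excellence. Let $(S,S^+)$ be the completion of the universal pro-finite Kummer \'etale cover of its generic fiber. This cover is log affinoid perfectoid \cite[\S5.3]{DLLZ1}. The ring $S^+$ is the $p$-adic completion of the union of the integral closures of $R$ in the finite Galois covers. Over $S$, the local system $\widehat\LL$ is constant; let $T$ be its module of sections. We fix an embedding $C\subset S$ and roots $m^\flat$ depending multiplicatively on $m\in P^{\gp}$.

Choose $m_1,\dots,m_d\in P^{\gp}$ which, together with $m_0$, form a basis of $P^{\gp}\otimes\Z_{(p)}$. If $\delta=1$, take the standard generators of $\N^a\oplus\Z^{d-a}$. We define the lattice
\[
\Lambda_R=\Lambda(z,z_{m_1}/\pi^\delta,\dots,z_{m_d}/\pi^\delta)\subset\OB(S),
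\]
taking $F=\breve K$ in \S\ref{s:rings}. The same formula makes sense on every log affinoid perfectoid object over $S$.

\begin{lemma}\label{lem:glue}
The lattice $\Lambda_R$ contains $R$ and is independent of the chart and of all choices. For each $n$, the quotients $\Lambda_R/\Fil^n$ glue to a subsheaf $\OA_n\subset\OB/\Fil^n$.
\end{lemma}

\begin{proof}
Consider the smaller lattice $\Lambda'=\Lambda(\varpi^\delta z,z_{m_1},\dots,z_{m_d})$. It satisfies $\Fil^1\Lambda'\subset\pi^\delta\Fil^1\Lambda_R$. Put $P'=P$ if $\delta=0$, and $P'=\N^a\oplus\Z^{d-a}$ if $\delta=1$.

Binomial series with exponent in $\Z_{(p)}$ have coefficients in $\Z_p$. So $z_m\in\Fil^1\Lambda'$ for $m\in P'^{\gp}$, and $\chi^m=[m^\flat](1+z_m)\in\Lambda'$ for $m\in P'$. Now $\Lambda'/\Fil^n$ is a $p$-complete nilpotent thickening of $S^+$. By \'etaleness, $R\to S^+$ lifts to it compatibly with the $\chi^m$. By uniqueness of continuous lifts, this lift is the structure map of $\OB/\Fil^n$. Hence $R\subset\Lambda'$.

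It follows that $z_u\in\Fil^1\Lambda'$ for every unit $u$ of $R$ and every choice of $u^\flat$. Taking $u=1$ accounts for changes of roots. The coordinates of any other chart are locally products of units and elements of $P'^{\gp}$. So the generators of the lattice of that chart lie in $\Fil^1\Lambda_R$, and by symmetry the two lattices agree. Finally, $\Lambda_R/\Fil^n$ defines a sheaf, because its graded pieces are finite free over $\widehat\mO^+$.
\end{proof}

\subsection{From points to polydiscs}

\begin{proposition}\label{prop:local}
Let $f$ be a section of $\mE$ over the generic fiber of $\Spf R$, and let $s>r$. There is an integer $c$ such that
\[
p^c\pi^{\lceil sn\rceil}f\in T\otimes(\Lambda_R+\Fil^n)\qquad\text{for all }n\ge1.
\]
\end{proposition}

\begin{proof}
Fix a rational $s_1$ with $r<s_1<s$.

\emph{Step 1: reduction to monomial charts.} A generic point $\eta$ of $\Spec R/\pi$ lies over a facet of $P$. Localizing $P$ along this facet gives $\N\oplus\Z^d$. So $\eta$ has a connected affine neighborhood $\Spf R_\eta$ which is \'etale over
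\[
\mO_K\langle q_0,w_1^{\pm1},\dots,w_d^{\pm1}\rangle/(q_0^{N}w_1^{n_1}\cdots w_d^{n_d}-\pi),
\]
where $N$ is the multiplicity of $\eta$. If $\delta=0$, choose $b$ prime to $p$ such that $e=bN$ satisfies $1/e\le s-s_1$. If $\delta=1$, take $q_0=\pi$, $w_i=\chi^{m_i}$ and $b=e=1$. Let $\Spf R'$ be a connected component of $\Spf R_\eta[q]/(q^b-q_0)$, and let $S'$ be the completed universal cover of its generic fiber. The ring $R'$ is regular and $R'/q$ is smooth over $k$. In $\OB(S')$ we have the lattice $\Lambda_{R'}$ given by the same formula as $\Lambda_R$. If $\delta=0$, it equals $\Lambda(z_q,z_{w_1},\dots,z_{w_d})$, because $q,w_1,\dots,w_d$ is another basis of $P^{\gp}\otimes\Z_{(p)}$.

Consider all maps $S\to S'$ over $R\to R'$, for all $\eta$. An element $a\in S$ whose images all lie in $S'^+$ belongs to $S^+$. Indeed, modulo $S^+$ we may assume that $a$ lies in a finite Galois cover. The elementary symmetric functions of its conjugates lie in $R[1/p]$ and are integral at every $\eta$. They lie in $R$ by normality, so $a$ is integral over $R$. By Lemma~\ref{lem:lattice}(2), it therefore suffices to prove the proposition over each $S'$.

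Put
\[
\xi_0=\frac{z_q}{\varpi^{s_1}},\qquad \xi_i=\frac{z_{w_i}}{[q^\flat]\varpi^{s_1}}\quad(1\le i\le d).
\]
Since $\pi=q^e\prod w_i^{n_i}$, the ring $\Lambda(\xi)$ is a lattice. The element $[q^\flat]$ is $\varpi^{1/e}$ times a unit of $\Ainf(S'^+)$. So, for both values of $\delta$,
\[
\pi^{\lceil sn\rceil}\Lambda(\xi)\subset\Lambda_{R'}+\Fil^n.
\]
It remains to show that $p^cf\in T\otimes\Lambda(\xi)$ for some $c$.

\emph{Step 2: a family of classical points.} Let $\tau$ be a $\bar k$-point of $\Spec R'/q$ lying over $\Sigma$, and put $\tau_i=w_i(\tau)$. Let $\sigma\in\bar k^d$. By Weierstrass preparation, the equation
\[
X^e\prod_i\big([\tau_i](1+[\sigma_i]X)\big)^{n_i}=\pi
\]
has a solution $\pi_F$ which is a root of an Eisenstein polynomial of degree $e$ over a finite unramified extension of $K$. Put $F=\breve K(\pi_F)$. By \'etaleness, there is a homomorphism $y\colon R'\to\mO_F$ lifting $\tau$ with
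\[
y(q)=\pi_F,\qquad y(w_i)=[\tau_i](1+[\sigma_i]\pi_F).
\]
It takes values in a finite extension of $K$, so it defines a classical point of $U$ specializing into $\Sigma$. The ramification index of this point divides $e$. Thus the point is tame in case (II) and unramified in case (III). In every case $\slope(\LL_y|_{G_F})\le r$.

Let $\tilde y\colon S'\to C$ be any extension of $y$. By functoriality, it induces $\tilde y\colon\OB(S')\to B_{\dR}^+$, and $\tilde y(f)\in D_{\dR}(\LL_y|_{G_F})$. Take $\pi_F^\flat=\tilde y(q^\flat)$. Then $x=\tilde y(\xi_0)$ satisfies $A_{F,s_1}=\Lambda(x)$. We claim that
\begin{equation}\label{eq:direction}
\tilde y(\xi_i)=a_ix,\quad\text{where }a_i\in\Ainf\otimes_{W(\bar k)}\mO_F\text{ and }\theta(a_i)\equiv\sigma_i\bmod\mathfrak m_C.
\end{equation}
Put $u=y(w_i)$ and $u^\flat=\tilde y(w_i^\flat)$. Write $u-[u^\flat]=a(\pi_F-[\pi_F^\flat])=a[\pi_F^\flat]z_F$. Then $a_i=a/[u^\flat]$. Apply the map to $\mO_F$ induced by $\mO_{C^\flat}\to\bar k$. It sends $[u^\flat]$ to $[\tau_i]$ and $[\pi_F^\flat]$ to $0$. So it sends $a$ to $[\tau_i\sigma_i]$ and $a_i$ to $[\sigma_i]$. This proves \eqref{eq:direction}. In particular, $\tilde y(\Lambda(\xi))\subset A_{F,s_1}$.

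After multiplying $f$ by a power of $p$, we may assume that $f\in T\otimes(\Lambda(\xi)+\Fil^{h+1})$. Proposition~\ref{prop:uniform} then gives an integer $c$, independent of $\tau$, $\sigma$ and $\tilde y$, such that
\[
\tilde y(p^cf)\in T\otimes A_{F,s_1}.
\]

\emph{Step 3: density.} We finish by applying Lemma~\ref{lem:lattice}(2) to the maps $\tilde y$. To verify its hypothesis, let $\Psi\in S'[X_0,\dots,X_d]$ be homogeneous, and suppose that
\[
\tilde y(\Psi)(1,\theta a_1,\dots,\theta a_d)\in\mO_C\qquad\text{for all }(\tau,\sigma,\tilde y).
\]
We must show that $\Psi$ has coefficients in $S'^+$. Suppose that it does not. Modifying $\Psi$ by a polynomial over $S'^+$, we may assume that its coefficients lie in a finite Galois cover of $R'[1/p]$, with group $G$. Their largest spectral norm equals $|\alpha|>1$ for some $\alpha\in\overline K$, and we may assume that the cover contains $\alpha$.

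The coefficients of $\Psi_1=\Psi/\alpha$ are integral over $R'$, and they are not all topologically nilpotent. By \eqref{eq:direction}, the reduction of $\tilde y(\Psi_1)$ vanishes at $(1,\sigma)$, for every extension $\tilde y$ of $y$. Write
\[
\prod_{g\in G}(\Theta-g\Psi_1)=\Theta^{|G|}+\sum_{l\ge1}c_l\Theta^{|G|-l},\qquad c_l\in R'[X_0,\dots,X_d].
\]
The $c_l$ are homogeneous, and their reductions vanish at $(\tau;1,\sigma)$ for all $\tau$ and $\sigma$. The points $\tau$ are Zariski dense in the smooth scheme $\Spec R'/q$, and $\sigma$ is arbitrary. Hence $c_l\equiv0\bmod q$ for all $l$. So $\Psi_1$ is nilpotent modulo $q$, and so are its coefficients. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:purity}
In cases (I) and (II), we have $\slope(\LL_y)\le r$ for every classical point $y\in U$.
\end{corollary}

\begin{proof}
Let $F$ be the completed maximal unramified extension of $K(y)$. Lift $y$ to a chart $R\to\mO_F$, and then to $\tilde y\colon S\to C$. By \eqref{eq:teich}, we have $\tilde y(\Lambda_R)\subset A_{F,0}$. Proposition~\ref{prop:local} and \eqref{eq:exp} give $\tilde y(f)\in T\otimes B^+_{F,r}$ for all sections $f$ of $\mE$ on the chart. These elements span $D_{\dR}(\LL_y|_{G_F})$ by (R3). We conclude by Proposition~\ref{prop:colmez}.
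\end{proof}

\section{The comparison theorem}\label{s:global}

\subsection{A Poincar\'e lemma with small denominators}
For $n\ge1$, consider the complex $\DR(\OB)/\Fil^n$, whose term in degree $j$ is $(\OB/\Fil^{n-j})\otimes\Omega^j_{\log}$. By (R1) and (R2),
\begin{equation}\label{eq:trunc}
H^i\big(\mX,\widehat\LL\otimes\DR(\OB)/\Fil^n\big)=H^i\otimes B_{\dR}^+/\Fil^n.
\end{equation}
Let $\mathcal C_n$ be the subcomplex with terms $\pi^{-\delta j}\OA_{n-j}\otimes_{\mO_\fY}\Omega^j_{\fY,\log}$.

\begin{proposition}\label{prop:poincare}
The cokernel of the natural map
\[
H^i\otimes_{\Z_p}A_0/\Fil^n\longrightarrow H^i(\mX,\widehat\LL\otimes\mathcal C_n)
\]
is killed by $\pi p^{(d+1)\lfloor\log_pn\rfloor}$.
\end{proposition}

\begin{proof}
Let $\mathbb A_n\subset\mathbb B_{\dR}^+/\Fil^n$ be the subsheaf on $\mX$ defined by the lattices $\Lambda(z)$. Its graded pieces are $\widehat\mO^+z^j$ for $0\le j<n$. By (R1), the cone of
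\[
R\Gamma(Y_{C,\ket},\LL)\otimes^L_{\Z_p}A_0/\Fil^n\to R\Gamma(\mX,\widehat\LL\otimes\mathbb A_n)
\]
is an extension of $n$ complexes whose cohomology is killed by $\varpi^{1/n}$. So its cohomology is killed by $\varpi$, and hence by $\pi$. Note that $A_0/\Fil^n$ is flat over $\Z_p$.

On a chart, put $\xi_i=z_{m_i}/\pi^\delta$. Then $\nabla\xi_i=\pi^{-\delta}(1+z_{m_i})\dlog m_i$. Grade the de Rham complex of $\Z[\xi_1,\dots,\xi_d]$ by giving $\xi_i$ and $d\xi_i$ weight $1$. By Lemma~\ref{lem:lattice}(1), we have locally
\[
\mathcal C_n=\bigoplus_{0\le\omega<n}\mathbb A_{n-\omega}\otimes_\Z\big(\Omega^\bullet_{\Z[\xi_1,\dots,\xi_d]}\big)_\omega.
\]
The summand of weight $0$ is $\mathbb A_n$. On the summand of weight $\omega$, contraction with the Euler vector field is a homotopy between $0$ and multiplication by $\omega$. So the cohomology sheaves of $\mathcal C_n/\mathbb A_n$ lie in degrees $0,\dots,d$ and are killed by $p^{\lfloor\log_pn\rfloor}$. Thus the hypercohomology of $\widehat\LL\otimes\mathcal C_n/\mathbb A_n$ is killed by $p^{(d+1)\lfloor\log_pn\rfloor}$. The two estimates together prove the proposition.
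\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{general}]
The last assertion is Corollary~\ref{cor:purity}. Put $V=H^i[1/p]$. Let $\alpha\in H^i_{\dR}(Y,\mE)$, and let $\mathrm{per}(\alpha)$ be its image under the comparison isomorphism. By \eqref{eq:plus}, it lies in $V\otimes B_{\dR}^+$. We show that it lies in $V\otimes B_r^+$.

Choose a finite \'etale covering of $\fY$ by charts. Since $\fY$ is separated, each term of its \v Cech nerve is a finite disjoint union of charts. Their generic fibers are affinoid, so $\alpha$ is represented by a cocycle $\mathbf f$ in the \v Cech--de Rham complex of $\mE$. In local bases of $\Omega^j_{\fY,\log}$, this cocycle is given by finitely many sections of $\mE$.

Fix $s>r$. By Proposition~\ref{prop:local}, there is a $c$ such that, for every $n$, the image of $p^c\pi^{\lceil sn\rceil}\mathbf f$ in $\widehat\LL\otimes\DR(\OB)/\Fil^n$ is a cocycle with values in the subcomplex $\widehat\LL\otimes\mathcal C_n$. It defines a class in $H^i(\mX,\widehat\LL\otimes\mathcal C_n)$. The image of this class in \eqref{eq:trunc} is $p^c\pi^{\lceil sn\rceil}\mathrm{per}(\alpha)$ modulo $\Fil^n$. By Proposition~\ref{prop:poincare}, each coordinate $a$ of $\mathrm{per}(\alpha)$ in a basis of $H^i/\mathrm{torsion}$ therefore satisfies
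\[
p^{c+(d+1)\lfloor\log_pn\rfloor}\pi^{\lceil sn\rceil+1}a\in A_0+\Fil^n\qquad\text{for all }n.
\]
Write $a=\sum_j[a_j]z^j$. In $A_0$, both $p$ and $\pi$ are powers of $\varpi$ up to units. So \eqref{eq:exp} gives
\[
v(a_{n-1})\ge-sn-O(\log n).
\]
As $s>r$ is arbitrary, $a\in B_r^+$.

The classes $\mathrm{per}(\alpha)$ span $D_{\dR}(V|_{G_{\breve K}})$. Proposition~\ref{prop:colmez} now gives conclusion (1), and also $\slope(V)\le r$.

Let $J$ be the kernel of the action of the inertia group of $K$ on $D_{\pst}(V)$. It is open in the inertia group, normal in $G_K$, and contains $G_K^{r+}$. Choose a finite Galois extension $K'/K$ such that the inertia subgroup of $G_{K'}$ is $J$. Then $\Gal(K'/K)^{r+}=1$ and $V$ is semistable over $K'$. Conclusion (2) holds with $D^i=D_{\st}(V|_{G_{K'}})$.
\end{proof}

Theorem~\ref{main} is case (II) of Theorem~\ref{general}. Corollary~\ref{cor:rank} follows from case (I) and Lemma~\ref{lem:degree}.

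\begin{remark}
In Theorem~\ref{main}, it is enough that $Y$ acquires a semistable model over a finite Galois extension $K_1$ fixed by $G_K^{r+}$, provided that one tests the tame points of $Y_{K_1}$. Indeed, in this case $G_K^{r+}=G_{K_1}^{\psi(r)+}$, where $\psi$ is the Herbrand function of $K_1/K$. The theorem over $K_1$ gives $\slope(H^i[1/p])\le r$ over $K$, and both conclusions follow as above.
\end{remark}

\subsection{Optimality}\label{ss:sharp}
If $\LL$ is pulled back from a representation $V$ of $G_K$ and $Y$ is geometrically connected, then $H^0[1/p]=V$. So the number $r$ in Theorem~\ref{main} cannot be lowered. The following examples have nontrivial geometric monodromy.

\begin{example}
Let $K=\Q_2$ and let $E$ be an elliptic curve $y^2=g(x)$. Let $U$ be the complement in $\mathbb P^1$ of $\infty$ and the roots of $g$. Let $\LL$ be the rank one local system attached to $\sqrt g$, so that $H^1[1/2]=H^1_{\et}(E_C,\Q_2)$. The curves below have potentially good reduction. Their conductor exponent at $2$ is $2+\mathrm{Sw}$, where $\mathrm{Sw}$ is the Swan conductor of $D_{\pst}(H^1[1/2])$. We have $\mathrm{Sw}\le2\slope(H^1[1/2])$.
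\begin{enumerate}
\item Let $g=x^3-4x$. The conductor is $2^6$, so the slope is at least $2$. The roots of $g$ are rational, so the marked line has a semistable model. Corollary~\ref{cor:rank} gives the bound $2$, which is therefore attained.
\item Let $g=x^3+x+1$. The conductor is $2^4\cdot31$, so the slope is at least $1$. The marked line has good reduction. At unramified points specializing away from the boundary, $g$ is a unit, so the stalks have slope at most $1$. Thus the bound in case (III) is attained.
\item Let $g=x^3-x$. The conductor is $2^5$, so the slope is at least $3/2$. Blowing up $\mathbb P^1_{\Z_2}$ at the point $x=1$ of the special fiber gives a semistable model of the marked line. At unramified points specializing away from the boundary, $g$ is a unit or $4$ times a unit, so the stalks have slope at most $1$. Hence ``tame'' cannot be replaced by ``unramified'' in case (II).
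\end{enumerate}
\end{example}

\begin{remark}
One might hope that every closed normal subgroup of $G_K$ which acts trivially on $D_{\pst}$ of the tame stalks also acts trivially on $D_{\pst}$ of the cohomology. The third example disproves this. The commutator subgroup of $G_K^{0+}$ acts trivially on all tame stalks, since they have rank one. Suppose that it acted trivially on $D_{\pst}(H^1[1/2])$. The image of inertia would then have an abelian normal subgroup of odd index, so its irreducible representations would have odd degree. The representation would be a sum of two mutually inverse characters, and its Swan conductor would be even. But $\mathrm{Sw}=3$.
\end{remark}

\end{document}
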